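# Modularity and holomorphic anomaly for Gromov–Witten classes of abelian schemes in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oberdieck conjectured that the Gromov–Witten classes of the universal abelian variety are quasimodular and satisfy a holomorphic anomaly equation, and that those of its powers are Siegel quasimodular. We prove all three conjectures in cohomology, in every genus and dimension. They follow from one theorem about an arbitrary polarized abelian scheme: the Givental flow generated by the dual Lefschetz operator carries the Gromov–Witten classes to the classes of explicit automorphic theta currents.

## 1. Introduction

### 1.1. The problem

Let $\mathcal X\to\mathcal A_h$ be the universal principally polarized abelian variety of dimension $h\ge1$. Let $\theta$ be its symmetric rigidified polarization and $\mathcal X^n$ its fibre power. For a class $\alpha$ on $\mathcal X^n$ and $2g-2+n>0$, put
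$$\mathcal C_g(\alpha)=\sum_{d\ge0}q^d\,\mathrm{pr}_*\big(\mathrm{ev}^*\alpha\cap[\overline{\mathcal M}_{g,n}(\mathcal X/\mathcal A_h,d)]^{\rm vir}\big),$$
where $\mathrm{pr}$ is the map to $\overline{\mathcal M}_{g,n}\times\mathcal A_h$.

Oberdieck [Ob, Conjectures A and B] conjectured that this series is quasimodular, that is, a polynomial in the Eisenstein series $G_2,G_4,G_6$, and predicted its derivative with respect to $G_2=-\frac1{24}+q+\cdots$. His Conjecture C is a Siegel analogue for the family $\mathcal X^k\to\mathcal A_h$. The conjectures are stated in Chow groups. To my knowledge, the best previous results are the following.

* **Dimension $h=1$.** Oberdieck and Pixton [OP] proved quasimodularity and the anomaly equation in cohomology.
* **Genus $g=1$.** Here the problem is a conjecture of Greer and Lian [GL2]. Iribar López [IL] proved it after the tautological projection of [CMOP]. It was recently proved in cohomology by García, Greer and Iribar López [GGI] and by Yao [Y]. Both papers report an independent proof by Cheek, Tamura and Xia.
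* **Genus $g=2$.** Oberdieck [Ob] treated descendent invariants with tautological insertions, after tautological projection.
* **Dimension $h=2$.** Quasimodularity of descendent invariants with tautological insertions is announced in [Ob], conditionally on the multiple cover formula for abelian surfaces.

### 1.2. Results

Let $\widetilde{\mathcal M}$ be the disjoint union of $\overline{\mathcal M}_{g-1,n+2}$ and all products $\overline{\mathcal M}_{g_1,S_1\cup\{n+1\}}\times\overline{\mathcal M}_{g_2,S_2\cup\{n+2\}}$, over the ordered stable splittings of $g$ and $\{1,\dots,n\}$. The gluing map $\mathrm{gl}:\widetilde{\mathcal M}\to\overline{\mathcal M}_{g,n}$ has degree two onto the normalized boundary. Write $\widetilde{\mathcal C}$ for the Gromov–Witten series with possibly disconnected domains in $\widetilde{\mathcal M}$. Let
$$f_\theta=(x_1-x_2)^*\theta^{h-1}/(h-1)!\in H^*(\mathcal X^2)$$
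be the class of the dual Lefschetz correspondence, and $f_\theta^{(i)}$ its action on the $i$-th factor.

**Theorem A.** *Conjectures A and B hold in cohomology for all $g,n,h$. Precisely, suppose $\alpha\in H^*(\mathcal X^n)$ satisfies $[N]^*\alpha=N^m\alpha$ for all $N\geq 1$. Then*
$$\mathcal C_g(\alpha)\in H^*(\overline{\mathcal M}_{g,n}\times\mathcal A_h)\otimes\mathrm{QMod}_{h(2g-2)+m},$$
$$\frac{d}{dG_2}\mathcal C_g(\alpha)=\mathrm{gl}_*\widetilde{\mathcal C}(\alpha\boxtimes f_\theta)-2\sum_{i=1}^n\psi_i\,\mathcal C_g(f^{(i)}_\theta\alpha).$$

Such classes $\alpha$ span $H^*(\mathcal X^n)$.

**Theorem B.** *Conjecture C holds in cohomology. For all $g,n,h,k$, the Gromov–Witten series of $\mathcal X^k\to\mathcal A_h$ converges on the Siegel half-space of degree $k$. It is a vector-valued Siegel quasimodular form for $\mathrm{Sp}_{2k}(\mathbb Z)$, with weight and anomaly equation given in §2.4.*

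There are also consequences in Chow groups.

**Corollary C.** *Let $\alpha\in \mathrm{CH}^*(\mathcal X^n)$ and $\zeta\in\mathrm{CH}^*(\overline{\mathcal M}_{g,n})$, and push $\zeta\cdot\mathcal C_g(\alpha)$ forward to $\mathrm{CH}^*(\mathcal A_h)_{\mathbb Q}[[q]]$. For all $g$ and $h$, its tautological projection is quasimodular and satisfies the pushed-forward anomaly equation. For $h\le3$ this holds without projection.*

I do not prove the conjectures in $\mathrm{CH}^*(\overline{\mathcal M}_{g,n}\times\mathcal A_h)$ itself.

### 1.3. Method

The starting point is an idea of Basalaev [Ba, §§4–5]. A Möbius transformation acts on a cohomological field theory, up to a change of base point, by a rescaling composed with the Givental action of $\exp(\sigma zr)$. Here $r$ is a single nilpotent operator, and the action is identified through its differential equation in $\sigma$. No semisimplicity is needed. Related uses of this $R$-matrix appear in [MR] and [OP].

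We take $r$ to be the dual Lefschetz operator and realize $\sigma$ as the variance of a Gaussian Thom form. The theta series of this form solves Givental's differential equation (§5) and tends to the virtual class as the variance tends to zero (§6). When the variance is inverse to the Kähler class, the series is automorphic (§4).

Theta series of Thom forms are due to Kudla and Millson [KM], and their Mathai–Quillen description to García and Branchereau [Ga, Br]. Their use in genus one was suggested in [GL2] and carried out with currents in [GGI]. Our Poisson summation is the momentum–winding expansion behind T-duality [GPR].

## 2. The general theorem

### 2.1. Notation

Let $X\to B$ be a polarized abelian scheme of relative dimension $h\geq1$. The base $B$ is a smooth connected separated Deligne–Mumford stack of finite type over $\mathbb C$. Cohomology has complex coefficients, and forms and currents are defined on orbifold charts.

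Let $L$ be the local system $H_1(X_b,\mathbb Z)$. Put $V=L\otimes\mathbb R=\mathrm{Lie}\,X$, with complex structure $J$. A local basis of $L$ gives *flat coordinates* on $V$ and on $X=V/L$. A form on $X^n$ is *invariant* if its coefficients do not depend on the flat fibre coordinates $x$.

Averaging forms or currents along the torus fibres is an idempotent chain map. It is a quasi-isomorphism locally on the base, hence globally, so it induces the identity on cohomology. In particular, invariant forms compute cohomology.

Let $\mathcal N$ be the lattice of global flat $J$-invariant integral alternating forms on $L$. We identify a form $T$ with the map $a\mapsto T(a,\cdot)$. Put
$$\mathfrak T=\{T=\xi+i\kappa\in\mathcal N_{\mathbb C}:\ \kappa(u,Ju)>0\text{ for }u\neq0\}.$$
A curve in a fibre has a degree $\beta\in\mathcal N^*$. Effective degrees lie in the dual of the cone of positive $\kappa$, so only finitely many have $\beta(\kappa)$ below a given bound. For $n\ge1$, let
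$$\mathcal C_{g,n,\beta}\in H^*(\overline{\mathcal M}_{g,n}\times X^n)$$
be the pushforward of the virtual class relative to $B$. Put $\mathcal C_{g,n}(T)=\sum_\beta\mathcal C_{g,n,\beta}\,e^{2\pi i\beta(T)}$.

### 2.2. The Givental flow

Write $\iota_k$ for contraction with $\partial/\partial x^k$. The dual Lefschetz operator
$$\Lambda_\kappa=\tfrac12\sum_{k,l}(\kappa^{-1})^{kl}\iota_l\iota_k$$
is a chain map on invariant forms, and $\Lambda_\kappa\kappa=h$. Let $\mathrm{Tr}_\kappa$ be the following operation on classes on $X^{n+2}$: apply $\Lambda_\kappa^{(n+1)}$, restrict to $x_{n+1}=x_{n+2}$, and integrate over this copy of $X$.

Consider a collection $\Phi_{g,n}\in H^*(\overline{\mathcal M}_{g,n}\times X^n)$ with $n\ge1$. Define $\widetilde\Phi$ on $\widetilde{\mathcal M}\times X^{n+2}$ to be $\Phi_{g-1,n+2}$ on the first component, and the cup product of the two corresponding classes on each other component. Set
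$$\mathfrak r_\kappa(\Phi)_{g,n}=\mathrm{gl}_*\mathrm{Tr}_\kappa\widetilde\Phi-2\sum_i\psi_i\Lambda^{(i)}_\kappa\Phi_{g,n}.\tag{2.1}$$

Define $R^s_\kappa\Phi$ as the solution of $\partial_s\Phi^s=\mathfrak r_\kappa(\Phi^s)$ with $\Phi^0=\Phi$. The first term of (2.1) involves only smaller values of $3g-3+n$, and the second is linear and nilpotent. So the solution exists, is unique, and is polynomial in $s\kappa^{-1}$ and $\Phi$.

This is Givental's action of $\exp(\pm2sz\Lambda_\kappa)$, the sign depending on conventions. For an elliptic curve it is the action used in [Ba].

### 2.3. The duality group

Give $L^*\oplus L$ the pairing $\langle(m,a),(m',a')\rangle=m\cdot a'+m'\cdot a$, and give $V^*\oplus V$ the complex structure $\mathcal J=(-J^t)\oplus J$. Let $\Gamma_X$ be the group of flat automorphisms of $L^*\oplus L$ preserving both. This is the group of Mukai, Polishchuk and Orlov; see [GLO].

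The graph $P_T=\{(Tv,v):v\in V_{\mathbb C}\}$ is isotropic and $\mathcal J$-stable. For $z=(Tv,v)$ we have
$$\langle z,\mathcal J\bar z\rangle=2i\kappa(v,J\bar v),$$
whereas this form vanishes on $V^*_{\mathbb C}$. Hence for $\gamma=(\gamma_{ab})\in\Gamma_X$, the space $\gamma P_T$ is the graph of
$$\gamma T=(\gamma_{11}T+\gamma_{12})j^{-1},\qquad j=\gamma_{21}T+\gamma_{22}\in\mathrm{GL}(V_{\mathbb C}).$$
The blocks of $\gamma$ are homomorphisms between $X$ and its dual, so $\gamma T\in\mathcal N_{\mathbb C}$. The formula for $\langle z,\mathcal J\bar z\rangle$ then gives $\gamma T\in\mathfrak T$.

The map $j$ is flat and commutes with $J$. It acts on invariant forms on $X^n$ by $j^*dx_i=j\,dx_i$.

**Theorem D.** *The series $\mathcal C_{g,n}(T)$ converges absolutely and locally uniformly on $\mathfrak T$. Its completion $\widehat{\mathcal C}(T)=R^{1/(8\pi)}_{\operatorname{Im}T}\,\mathcal C(T)$ satisfies*
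$$\widehat{\mathcal C}_{g,n}(\gamma T)=\det(j)^{g+n-1}\,(j^{-1})^*\,\widehat{\mathcal C}_{g,n}(T)\qquad(\gamma\in\Gamma_X).\tag{2.2}$$

### 2.4. Deduction of A, B and C

For $n=0$ the Gromov–Witten classes and both sides of the anomaly equation vanish by translation invariance. So assume $n\ge1$.

*Theorem B.* Take $X=\mathcal X^k$ and $T=\tau\otimes\theta$, with $\tau$ in the Siegel half-space. The principal polarization identifies $L^*\oplus L$ with $\mathbb Z^{2k}\otimes H_1(\mathcal X_b,\mathbb Z)$, paired by the product of the two symplectic forms. Thus $\mathrm{Sp}_{2k}(\mathbb Z)\subset\Gamma_X$. It acts on $\tau$ in the usual way, with $j=(c\tau+d)\otimes1$.

By Theorem D, $\widehat{\mathcal C}_{g,n}$ is a polynomial in the entries of $(\operatorname{Im}\tau)^{-1}$ whose coefficients are convergent Fourier series supported on positive semidefinite matrices. It transforms with the factor
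$$\det(c\tau+d)^{2h(g+n-1)}\big((c\tau+d)^{-1}\big)^*.$$
Its constant term $\mathcal C_{g,n}$ is therefore, by definition, a Siegel quasimodular form. Its linear term is $\frac1{8\pi}\mathfrak r_{\operatorname{Im}\tau\otimes\theta}(\mathcal C)_{g,n}$. This is the holomorphic anomaly equation.

*Theorem A.* Take $k=1$. The class $\alpha$ has fibre degree $m$, so it pairs with the part of $\widehat{\mathcal C}_{g,n}$ of fibre degree $2hn-m$. This part is an almost holomorphic modular form of weight
$$2h(g+n-1)-(2hn-m)=h(2g-2)+m.$$
Every such form is a polynomial in $G_2+1/(8\pi\operatorname{Im}\tau)$, $G_4$ and $G_6$ [KZ]. Hence $\mathcal C$ is quasimodular and $d\mathcal C/dG_2=\mathfrak r_\theta(\mathcal C)$.

A contraction has no component of top fibre degree, so $\Lambda_\theta$ is self-adjoint for fibre integration. The diagonal has class $(x_1-x_2)^*\theta^h/h!$, and $\Lambda_\theta^{(1)}$ sends it to $f_\theta$. Pairing (2.1) with $\alpha$ now gives the stated equation. ∎

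Using the transformation law of $G_2$, Theorem A can be written as
$$\mathcal C(\gamma\tau)=(c\tau+d)^{\rm wt}R_\theta^{\,\sigma}\mathcal C(\tau),\qquad \sigma=\frac{ic}{4\pi(c\tau+d)},$$
where $\mathrm{wt}$ is the weight grading. This is invariance under the higher-dimensional analogue of Basalaev's action.

*Corollary C.* The tautological projection of $z\in\mathrm{CH}^*(\mathcal A_h)$ is determined by the numbers $\int\bar z\,\lambda_hP(\lambda)$ on a smooth toroidal compactification, where $P$ runs over polynomials in the Hodge classes. The class $\lambda_h$ vanishes on the normalized boundary components [CMOP].

If $z$ is homologically trivial, then the cohomology class of $\bar z$ is a sum of Gysin images from those components [De, 8.2.8]. So all these numbers vanish. Thus the projection factors through cohomology, and Theorem A applies. For $h\le3$ the rational Chow ring of $\mathcal A_h$ is tautological [vdG], so the projection is the identity. ∎

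The rest of the paper proves Theorem D.

## 3. Periods and the virtual class

### 3.1. Local coordinates

Put $r=g+n-1$. For a stable curve $C$ with marked points $P=\{z_1,\dots,z_n\}$, the spaces $H^0(C,\omega_C(P))$ form a bundle $\mathbb E$ of rank $r$. Let $\mathrm{Fr}\to\overline{\mathcal M}_{g,n}$ parametrize nonzero tangent vectors at all the $z_i$.

Take a small polydisc chart $D$ centred at a stable curve. Let $t_e=0$ be the boundary branches, indexed by the nodes $e$, and put $\ell_e=-\log|t_e|/2\pi$. Let $t_1,\dots,t_n$ be linear fibre coordinates on $\mathrm{Fr}$.

On a nearby smooth curve choose a symplectic system $A_j,B_j$ for $1\le j\le r$, as follows.

* For $j\le g$ they are cycles in $C\setminus P$.
* For $i<n$, $A_{g+i}$ is a positive loop around $z_i$, and $B_{g+i}$ is a path from $z_n$ to $z_i$.
* The lattice $\mathsf A=\langle A_1,\dots,A_r\rangle=\mathbb Z^r$ contains every vanishing cycle $\rho_e$.

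Let $\rho_i\in\mathsf A$ be the loop around $z_i$, so that $\sum_{i=1}^n\rho_i=0$. We always extend $g$-tuples by zero to $r$-tuples. For a tuple $a$ we write $a_e=\sum_j(\rho_e)_ja_j$.

**Lemma 1.** *The differentials $\omega_1,\dots,\omega_r$ dual to the $A_j$ extend to a frame of $\mathbb E$ on $D$. There is a symmetric matrix*
$$\Omega=\Omega_0+\sum_e\frac{\log t_e}{2\pi i}\rho_e\rho_e^t+\sum_{i=1}^n\frac{\log t_i}{2\pi i}\rho_i\rho_i^t,\tag{3.1}$$
*with $\Omega_0$ holomorphic on $D$, having the following properties.*

1. *$\Omega_{jk}=\int_{B_j}\omega_k$ for $k\le g$.*
2. *Over smooth curves, $Y=\operatorname{Im}\Omega$ is the Gram matrix of a Hermitian form on the pullback of $\mathbb E$ to $\mathrm{Fr}$, independent of all choices. It is positive when the $t_i$ are small.*
3. *After shrinking $D$, there is $c>0$ with $u\cdot Yu\ge c\,(|u|^2+\sum_e\ell_eu_e^2)$ for all $u\in\mathbb R^g$.*

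*Proof.* Glue a fixed $(n+2)$-pointed rational curve to $C$ along $P$. The result $C^+$ is stable of genus $r$, and $H^0(\omega_{C^+})=H^0(\omega_C(P))$.

We use the classical description of periods near a stable curve [Fa, HN]. If the $A$-cycles span a lattice containing the vanishing cycles, then the normalized differentials extend to a frame. Moreover, the period matrix is a holomorphic matrix plus $\sum\frac{\log t}{2\pi i}\rho\rho^t$, summed over the nodes.

Apply this to $C^+$ and let $\Omega_0$ be the restriction of the holomorphic part to $D$. The normal coordinates at the $n$ new nodes are the $t_i$. This gives (3.1) and (1).

The form with matrix $Y$ is the asymptotic form of the Hodge metric along these normal directions, so it is intrinsic. It is positive on holomorphic differentials, which form the common kernel of the $\rho_i$. This proves (2).

At the centre of $D$, the matrix $\operatorname{Im}\Omega_0$ is positive on $\{u\in\mathbb R^g:u_e=0\text{ for all }e\}$, where it is the Hodge metric of the normalization. This gives (3) once the $\ell_e$ are large. ∎

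Let $W=\mathbb E^*\otimes_{\mathbb C}V$, a bundle on $S=\overline{\mathcal M}_{g,n}\times B$. Locally $W=\mathsf A\otimes V$, with flat coordinates $w=(w',w'')\in V^g\times V^{n-1}$.

**Convention.** The matrix $\Omega$ acts on $V^r$ as the real operator $\operatorname{Re}\Omega\otimes1+Y\otimes J$. On $V_{\mathbb C}^r$ we use its complex-linear extension. Thus scalar multiplication by $i$ on $V_{\mathbb C}$ is distinct from $J$.

The $\rho_i=2\pi i\operatorname{Res}_{z_i}$ are global sections of $\mathbb E^*$. Define
$$\overline W=W\Big/\sum_i\rho_i\otimes L,\qquad \nu:\overline{\mathcal M}_{g,n}\times X^n\to\overline W,\quad\nu(x)=\sum_i\rho_i\otimes x_i .$$
The space $\overline W$ is a torus bundle over the vector bundle $F=H^1(C,\mathcal O_C)\otimes V$, whose coordinate is $w'$. The map $\nu$ is a submersion onto $\{w'=0\}$, given by $w''_i=x_i-x_n$.

### 3.2. The virtual class as an analytic cycle

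A class $\varphi\in H^1(C,P;V)$ on a smooth curve has $A$-periods $a\in V^g$ and $B$-periods $b\in V^r$. By the bilinear relations, its image in $W=H^1(C,\mathcal O(-P))\otimes V$ is, with a fixed choice of sign,
$$\sigma_\varphi=\Omega a-b.$$
Choosing an integral lift, every $\varphi\in H^1(C,L)$ gives a well-defined point $\sigma_\varphi\in\overline W$. Its degree is $\beta_\varphi(T)=T(a,b):=\sum_{j\le g}T(a_j,b_j)$.

Let $\mathcal L_\beta\to S$ be the étalé space of classes in $H^1(C,L)$ of degree $\beta$, with $C$ stable. In a chart these classes are the pairs $(a,b)\in L^g\times L^g$ of degree $\beta$ such that $a_e=0$ whenever $t_e=0$. By (3.1), $\sigma$ extends to a holomorphic map $\mathcal L_\beta\to\overline W$.

Fix a positive $\kappa$ and put $\|a\|^2=\sum_{j,k} Y_{jk}\kappa(a_j,Ja_k)$.

**Lemma 2.** *Fix $\beta$ and $R_0>0$. Every point of $S$ has a chart, and a finite set $\mathcal S\subset\{a\in L^g:a_e=0\text{ for all }e\}$ containing $0$, such that throughout the chart*
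$$\|a\|^2>4|\kappa(a,w')|+4|\beta(\kappa)|\qquad(a\in L^g\setminus\mathcal S,\ |w'|\le R_0).$$

*Proof.* By Lemma 1(3), the right side is $O(\|a\|+1)$. So the inequality holds whenever $\|a\|$ exceeds a fixed constant. This happens if $|a|$ is large. After shrinking the chart, it also happens if some $a_e\ne0$. ∎

**Proposition 3.** *The map $\sigma:\mathcal L_\beta\to\overline W$ is proper, and $\nu^*[\sigma_*\mathcal L_\beta]=\mathcal C_{g,n,\beta}$.*

*Proof.* If $\sigma_\varphi=w$, then $\beta(\kappa)=\kappa(a,\Omega a-w)=\|a\|^2-\kappa(a,w')$. For $|w'|\le R_0$, Lemma 2 forces $a\in\mathcal S$, and then $b$ is bounded. So only finitely many sheets meet this region. Each is a graph $w=\Omega_0a-b$ over the whole chart. This proves properness.

Abelian varieties contain no rational curves, so our stable maps have stable domains. Their moduli space is $\mathcal M^0\times_BX$, where $\mathcal M^0$ parametrizes maps $u$ with $u(z_n)=0$. The virtual class is pulled back from $\mathcal M^0$.

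The deformation complex of $\mathcal M^0$ over $S$ is $R\Gamma(C,\mathcal O(-z_n))\otimes V=F[-1]$; compare [GL1, §2]. Thus $\mathcal M^0\to S$ is unramified. Its virtual class is the intersection of its normal cone, embedded in $F$, with the zero section.

Apply the sequence $0\to L\to\mathcal O_C\otimes V\to X\to0$ to curves over Artinian bases. It shows that maps modulo translation are exactly the classes in $H^1(C,L)$ that vanish in $F$. Hence $(\mathcal M^0)^{\rm an}$ is the zero scheme of the section $\sigma^*w'$ of $F$ on $\mathcal L_\beta$.

Since $\mathcal L_\beta\to S$ is étale, this zero scheme has the same normal cone as $\mathcal M^0\to S$. The intersection of a cone in $F$ with the zero section depends only on its Segre class and on $c(F)$ [Fu, Example 4.1.8]. So the virtual class is the localized Euler class of $\sigma^*w'$.

Finally, on the zero locus,
$$(\sigma_\varphi)_{g+i}\equiv\int_{B_{g+i}}du=u(z_i)-u(z_n)\pmod L.$$
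Thus restricting $[\sigma_*\mathcal L_\beta]$ to $\{w'=0\}$ gives the pushforward of $[\mathcal M^0]^{\rm vir}$ by evaluation. Pulling back by $\nu$ proves the claim. ∎

## 4. The theta current

### 4.1. A Gaussian Thom form

Consider an oriented real bundle of even rank with a metric and a metric connection $\nabla$. In an oriented frame let $K$ be the inverse Gram matrix. For a vector $\alpha$ of one-forms, write
$$\mathrm{vol}(\alpha)=\alpha^1\wedge\alpha^2\wedge\cdots=\int d\eta\,e^{\alpha\cdot\eta}.$$
This is a Berezin integral in odd variables $\eta_k$ that anticommute with one-forms. The Mathai–Quillen form [MQ] is the frame-independent expression
$$U=(\det K)^{-1/2}\int d\eta\,\exp\Big(-\pi\, w\cdot K^{-1}w+\nabla w\cdot\eta-\frac1{4\pi}\sum(\nabla^2\!\cdot K)^{kl}\eta_k\eta_l\Big),$$
where $\nabla^2\!\cdot K$ is the curvature matrix times $K$.

**Lemma 4.** *Suppose $\nabla=d-\frac12dM\,K^{-1}$, where $M$ is a real matrix function with symmetric part $K$. Then*
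$$U=\int e^{2\pi i\,p\cdot w}\,\widehat U(p)\,dp,\qquad\widehat U(p)=e^{-\pi\,p\cdot Mp}\,\mathrm{vol}\big(dw+\tfrac i2dM\,p\big).$$

*Proof.* Put $\zeta^l=\frac1{4\pi}\sum_kdM^{kl}\eta_k$. Gaussian integration in $p$ turns the right side into
$$(\det K)^{-1/2}\int d\eta\,\exp\big(-\pi(w+\zeta)\cdot K^{-1}(w+\zeta)+dw\cdot\eta\big).$$
The terms linear in $\eta$ give $\nabla w\cdot\eta$. The quadratic term is $\frac1{16\pi}\sum(dM\,K^{-1}dM^t)^{kl}\eta_k\eta_l$. Since $2\,dK=dM+dM^t$, the curvature satisfies $\nabla^2\!\cdot K=-\frac14dM\,K^{-1}dM^t$. So the two expressions agree. ∎

Each integrand is the pullback of $e^{2\pi i\,p\cdot z}\mathrm{vol}(dz)$ by $z=w+\frac i2Mp$. In particular, $U$ is closed.

Now work over smooth curves, on the part of $\mathrm{Fr}$ where $Y>0$. Give $\mathbb E^*$ the metric dual to $Y$ and its Chern connection $d-\frac1{2i}d\Omega\,Y^{-1}$. Give $V$ the metric $\kappa(\cdot,J\cdot)$ and the complex-linear metric connection $d-\frac12J\,dJ$. Both constructions are global. Let $U_\kappa$ be the Mathai–Quillen form of the tensor product $W$.

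Lemma 4 applies in flat coordinates with
$$M=\Omega\kappa^{-1}=\operatorname{Re}\Omega\otimes\kappa^{-1}+Y\otimes J\kappa^{-1},\qquad K=Y\otimes J\kappa^{-1}.$$
Indeed, $\kappa^{-1}$ is flat and skew, $J\kappa^{-1}$ is the inverse metric on $V$, and
$$dM\,K^{-1}=(dY-J\,d\operatorname{Re}\Omega)\,Y^{-1}+J\,dJ.$$

### 4.2. Poisson summation

Let $T=\xi+i\kappa$. Let $\alpha$ be a form on $W$ whose coefficients are polynomials in $w$ times $e^{-\pi w\cdot K^{-1}w}$. Define
$$\Sigma_T\alpha=\sum_{\varphi\in H^1(C,L)}e^{2\pi i\beta_\varphi(T)}\int_{\tilde\varphi}(w\mapsto w-\sigma_{\tilde\varphi})^*\alpha .\tag{4.1}$$
The integral is over all flat lifts $\tilde\varphi\in H^1(C,P;V)$ of $\varphi$, with the integral lifts having covolume one. This definition is intrinsic, and the result descends to $\overline W$.

With $b^\natural=b-(\operatorname{Re}\Omega)a$, we have
$$2\kappa(a,b)+\sigma_{\tilde\varphi}\cdot K^{-1}\sigma_{\tilde\varphi}=\|a\|^2+b^\natural\cdot K^{-1}b^\natural .$$
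This is positive definite, so (4.1) converges locally uniformly with all derivatives. Define
$$\Theta(T)=\Sigma_TU_\kappa=\sum_\beta e^{2\pi i\beta(T)}\Theta_\beta(\kappa),$$
where $\Theta_\beta(\kappa)$ collects the terms of degree $\beta$.

Fix $a$ and apply Poisson summation in $b$. If $\alpha=\int e^{2\pi ip\cdot w}\widehat\alpha(p)\,dp$, we obtain
$$\Sigma_T\alpha=\sum_{\lambda=(m,a)\in(L^*\oplus L)^g}(w\mapsto w-\Omega a)^*\big(e^{2\pi i\,p\cdot w}\widehat\alpha(p)\big),\qquad p=m-Ta.\tag{4.2}$$
The last $n-1$ components of $p$ vanish because the corresponding components of $b$ are integrated. Put
$$v=a-\tfrac i2\kappa^{-1}p=(2i\kappa)^{-1}\bar p.$$
Lemma 4 gives the main formula:
$$\boxed{\ \Theta(T)=\sum_\lambda\Theta_\lambda,\qquad\Theta_\lambda=e^{2\pi i\,p\cdot(w-\Omega v)}\ \mathrm{vol}\big(d(w-\Omega v)\big).\ }\tag{4.3}$$

Each $\Theta_\lambda$ is single-valued in the punctured chart, because $p\cdot Qv=\sum Q_{jk}\,m_j\cdot a_k\in\mathbb Z$ for integral symmetric $Q$. Also $\rho_i^tv=0$, so (4.3) does not involve the $t_i$. Hence $\Theta$ descends from $\mathrm{Fr}$ to a closed form on $\overline W$ over $\mathcal M_{g,n}\times B$.

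**Proposition 5.** *The form $\nu^*\Theta(T)$ satisfies the transformation law (2.2).*

*Proof.* The vector $v$ is characterized by $\lambda=(Tv,v)+\overline{(Tv,v)}$. The covector $p$ is $u\mapsto\langle\lambda,(Tu,u)\rangle$. So replacing $(T,\lambda)$ by $(\gamma T,\gamma\lambda)$ replaces $(p,v)$ by $(p\circ j^{-1},jv)$.

Since $j$ is flat and commutes with $\Omega$, the new term in (4.3) is $\det(j)^r$ times the old term with $j^{-1}w$ substituted for $w$. Sum over $\lambda$ and pull back by $\nu$. ∎

### 4.3. Extension across the boundary

Let $I$ be a set of nodes in a chart. Use the coframe consisting of $d\log t_e$ and $d\log\bar t_e$ for $e\in I$, together with the differentials of all other real coordinates. Call a form *$I$-tame* if:

* it is smooth where $\prod_{e\in I}t_e\ne0$;
* its coefficients, and all their derivatives along the dual frame, are locally $O(\prod_{e\in I}|t_e|^c)$ for some $c>0$.

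A form is *tame* if it is locally a sum $\alpha=\sum_I\alpha_I$ of such forms. We need three facts.

**(T1)** *Tame forms are locally integrable, and $d$ commutes with passing to currents.*

Cut off $\alpha_I$ near the divisors $t_e=0$, $e\in I$, by functions $\chi(t_e/\delta)$. Their differentials are bounded in the coframe and have shrinking supports. Apply dominated convergence as $\delta\to0$.

**(T2)** *Put $\varepsilon_e=d\arg t_e/2\pi$ and $\alpha^e=\sum_{I\not\ni e}\alpha_I$. As currents,*
$$d(\varepsilon_e\wedge\alpha)=-\varepsilon_e\wedge d\alpha+\delta_{\{t_e=0\}}\wedge\alpha^e.$$

If $e\in I$, then $\varepsilon_e\wedge\alpha_I$ is tame and (T1) applies. Otherwise use the same cutoffs and $d\varepsilon_e=\delta_{\{t_e=0\}}$.

**(T3)** *On closed tame forms, pullback by $\nu$ induces the usual pullback in cohomology. Wedge products of forms from the two factors of a component of $\widetilde{\mathcal M}$ induce cup products.*

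For the first claim, a smooth splitting of $\mathbb E^*\to H^1(C,\mathcal O)$ gives a fibrewise linear deformation retraction of $\overline W$ onto $\{w'=0\}$. Its homotopy operator preserves tameness, and $\nu$ is a submersion onto that locus.

For the second, each factor is a smooth form in the $X$- and $B$-directions with values in currents on a compact moduli orbifold. Wedge products of such objects on different moduli factors are defined and satisfy the Leibniz rule. Green's operator on each orbifold writes the corresponding factor as a smooth closed form plus $d$ of another such object. The claim follows.

**Proposition 6.** *The form $\Theta(T)$ is tame. It defines a closed current on $\overline W$ depending smoothly on $T$, and $\Theta^e=\sum_{\lambda_e=0}\Theta_\lambda$.*

*Proof.* Let $I=\{e:\lambda_e\ne0\}$. By (3.1),
$$\Omega v=\Omega_0v+\sum_{e\in I}\rho_e\otimes\Big(\frac{\arg t_e}{2\pi}+\ell_eJ\Big)v_e .$$
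So $\Theta_\lambda$ is smooth across the other boundary divisors.

We have $|e^{-2\pi ip\cdot\Omega v}|=e^{-\pi p\cdot K\bar p}$, and $\lambda\mapsto p$ extends to a real-linear isomorphism. By Lemma 1(3), the coefficients of $\Theta_\lambda$ in the coframe for $I$ are bounded by a polynomial in $|\lambda|$ and $(\ell_e)_{e\in I}$ times
$$\exp\Big(-c|\lambda|^2-c\sum_{e\in I}\ell_e\Big).$$
This bound is locally uniform in $w$ and $T$. The same bound, with other polynomials, holds for all derivatives along the dual frame and in $T$. Hence the sum over all $\lambda$ with a given $I$ is $I$-tame. Apply (T1). ∎

It follows that
$$\Theta_\beta(\kappa)=\int_{\mathcal N_{\mathbb R}/\mathcal N}e^{-2\pi i\beta(\xi+i\kappa)}\,\Theta(\xi+i\kappa)\,d\xi\tag{4.4}$$
is also a closed, locally integrable current. Write $Z(T)=[\nu^*\Theta(T)]$ and $Z_\beta(\kappa)=\nu^*[\Theta_\beta(\kappa)]$. By smoothness in $\xi$, the Fourier series
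$$Z(T)=\sum_\beta e^{2\pi i\beta(T)}Z_\beta(\kappa)$$
converges absolutely.

## 5. The differential equation

**Proposition 7.** *For $s>0$, coefficientwise in $\beta$,*
$$\partial_sZ_\bullet(\kappa/s)=\frac1{8\pi}\,\mathfrak r_\kappa\big(Z_\bullet(\kappa/s)\big).$$

*Proof.* Since $\mathfrak r_{\kappa/s}=s\,\mathfrak r_\kappa$, it suffices to treat $s=1$.

**Step 1: a primitive over smooth curves.** The form $U_{\kappa/s}$ is the pullback of $U_\kappa$ by $w\mapsto w/\sqrt s$. Let $E$ be the Euler vector field of $W$. Then
$$\dot\Theta:=\Sigma_T\big(\partial_sU_{\kappa/s}|_{s=1}\big)=d\,\Xi,\qquad\Xi=\Sigma_T\big(-\tfrac12\iota_EU_\kappa\big).$$
The form $\dot\Theta$ is a derivative of $\Theta$ with respect to $\bar T$. So it is tame, and its Fourier coefficients are $\partial_s\Theta_\beta(\kappa/s)|_{s=1}$.

Let $\iota_k$ now denote contraction with $\partial/\partial w^k$. For a symmetric $r\times r$ matrix $Q$, put
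$$\Lambda[Q]=\tfrac12\sum(Q\otimes\kappa^{-1})^{kl}\iota_l\iota_k,\qquad\Lambda_e=\Lambda[\rho_e\rho_e^t],\qquad\Lambda_i=\Lambda[\rho_i\rho_i^t].$$
Then $\nu^*\Lambda_i=\Lambda^{(i)}_\kappa\nu^*$. Lemma 4 gives
$$\partial_{p_l}\widehat U=\Big(-2\pi(Kp)^l+\tfrac i2\sum_kdM^{kl}\iota_k\Big)\widehat U.$$
Integrating by parts in $p$, we find
$$\widehat{\iota_EU}=-\frac1{2\pi i}\sum_l\iota_l\,\partial_{p_l}\widehat U=\Big(-i\,\iota_{Kp}+\frac1{4\pi}\sum_{k,l} dM^{kl}\iota_l\iota_k\Big)\widehat U .$$
Only the skew part of $M$ contributes to the last sum. By (4.2),
$$\Xi=\frac i2\sum_\lambda\iota_{Kp}\Theta_\lambda-\frac1{4\pi}\Lambda[d\operatorname{Re}\Omega]\,\Theta .$$
The first sum is independent of the $t_i$, and it is tame by the estimates in Proposition 6. Substituting (3.1) gives
$$\Xi=(\text{a tame form on }\overline W)-\frac1{4\pi}\sum_e\varepsilon_e\wedge\Lambda_e\Theta-\frac1{4\pi}\sum_i\frac{d\arg t_i}{2\pi}\wedge\Lambda_i\Theta.\tag{5.1}$$

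**Step 2: descent and residues.** Choose smooth Hermitian metrics on the tangent lines at the markings, over all of $\overline{\mathcal M}_{g,n}$. Let $\vartheta_i$ be their angular connection forms on $\mathrm{Fr}$. Locally $\vartheta_i-d\arg t_i/2\pi$ is a smooth form on the base, and $d\vartheta_i$ represents $\psi_i$.

By (5.1), the globally defined form
$$\Xi^\circ=\Xi+\frac1{4\pi}\sum_i\vartheta_i\wedge\Lambda_i\Theta$$
descends from $\mathrm{Fr}$ and is locally integrable on $\overline W$. The forms $\Lambda_i\Theta$ are closed, since $\Theta$ is closed and invariant along $\rho_i\otimes V$. Now (T1) and (T2) give an identity of currents:
$$d\,\nu^*\Xi^\circ=\nu^*\dot\Theta+\frac1{4\pi}\sum_id\vartheta_i\wedge\Lambda_\kappa^{(i)}\nu^*\Theta-\frac1{4\pi}\sum_e\delta_{\{t_e=0\}}\wedge\nu^*\Lambda_e\Theta^e.\tag{5.2}$$

**Step 3: identification of the residue.** Mark with a tilde the objects attached to the normalization of $C$ at $e$. If it is disconnected, take direct sums of lattices and bundles, and the wedge product of the two theta forms. We claim that
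$$(\nu^*\Lambda_e\Theta^e)|_{t_e=0}=\mathrm{Tr}_\kappa(\tilde\nu^*\widetilde\Theta).\tag{5.3}$$
Both sides are locally integrable forms, so it suffices to check this at curves with exactly one node.

Choose the cycles compatibly with cutting along the vanishing cycle. Put $\rho=\rho_{n+1}+\rho_{n+2}$, which is primitive and nonzero because $n\ge1$. Then $\mathsf A=\widetilde{\mathsf A}/\mathbb Z\rho$, and $\rho_{n+1}$ maps to $\pm\rho_e$. Let $\varpi:\widetilde W\to W$ be the quotient by $\rho\otimes V$.

An index $\lambda$ in (4.3) is a homomorphism $\mathsf A\to L^*\oplus L$ that kills $\rho_1,\dots,\rho_n$. Those with $\lambda_e=0$ are therefore exactly the indices for the normalization. For such $\lambda$, on $t_e=0$,
$$\tilde p=p\circ\varpi,\qquad\varpi(\widetilde\Omega\tilde v)=\Omega_0v .$$
The second equality holds because both sides are the $B_j$-periods of the same holomorphic differential on the normalization.

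By (4.3), contracting $\widetilde\Theta_\lambda$ with the unit volume multivector of $\rho\otimes V$ gives $\varpi^*\Theta_\lambda$. On $X^{n+2}$, the direction $\rho\otimes V$ is simultaneous translation of $x_{n+1}$ and $x_{n+2}$. So this contraction is the fibre integration in $\mathrm{Tr}_\kappa$. Moreover, $\Lambda_\kappa^{(n+1)}$ corresponds to $\Lambda_e$ under $\varpi\tilde\nu$, and $\varpi\tilde\nu=\nu$ on $x_{n+1}=x_{n+2}$. This proves (5.3).

The map $\mathrm{gl}$ has degree two onto the normalized boundary. Hence (5.2), (5.3) and (T3) give
$$[\nu^*\dot\Theta]=\frac1{8\pi}\Big(\mathrm{gl}_*\mathrm{Tr}_\kappa\widetilde Z(T)-2\sum_i\psi_i\Lambda_\kappa^{(i)}Z(T)\Big).$$
Taking Fourier coefficients in $\xi$ finishes the proof. ∎

## 6. The initial condition

**Proposition 8.** *As $y\to\infty$, $Z_\beta(y\kappa)\to\mathcal C_{g,n,\beta}$.*

*Proof.* We show that $\Theta_\beta(y\kappa)$ converges, as a current on $\overline W$, to the average of $\sigma_*\mathcal L_\beta$ along the torus fibres. This suffices by Proposition 3: averaging acts trivially on cohomology, as in §2.1, and convergence of closed currents implies convergence of their classes.

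The assertion is local. Take a test form supported in $|w'|\le R_0$ over a chart from Lemma 2. Let $y\ge1$, and let $\xi$ range over a bounded fundamental domain for $\mathcal N$. Put $\mu=m-\xi a$. The symbols $K$, $M$ and $\|a\|$ refer to the fixed $\kappa$. We split the sum according to $a$.

**Terms with $a\notin\mathcal S$.** Use (4.3) and (4.4) with $T=\xi+iy\kappa$, so that $p=\mu-iy\kappa a$. The exponential factor has modulus
$$\exp\Big(2\pi y\beta(\kappa)+2\pi y\,\kappa(a,w')-\pi y\|a\|^2-\frac\pi y\,\mu\cdot K\mu\Big).$$
If $\lambda_e\neq0$, then either $a_e$ is a nonzero lattice vector or $\mu_e=m_e$ is one. So Lemmas 1(3) and 2 bound this modulus by
$$\exp\Big(-cy|a|^2-\frac cy|\mu|^2-\frac cy\sum_{\lambda_e\ne0}\ell_e\Big).$$
In the coframe of Proposition 6, the remaining coefficients are polynomially bounded in $|a|$, $|\mu|$ and these $\ell_e$.

Integrating and summing over $m$ gives $O(y^N|a|^Ne^{-cy|a|^2})$ for some fixed $N$. Since $0\in\mathcal S$, the sum over $a\notin\mathcal S$ tends to zero.

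**Terms with $a\in\mathcal S$.** Fix one of these finitely many $a$. All $a_e$ vanish, so $u=w-\Omega_0a$ is a smooth fibre coordinate over the whole chart.

To select the terms of degree $\beta$, weight the sum over $b$ by $e^{2\pi i\xi(a,b)}$ and integrate against $e^{-2\pi i\beta(\xi)}d\xi$. By Poisson summation the weighted sum is
$$\sum_m e^{2\pi i\,\mu\cdot u-\pi\mu\cdot K\mu/y}\ \mathrm{vol}\Big(du+\frac i{2y}dM\,\mu\Big).\tag{6.1}$$
Pair this with the test form and integrate first over $u$. This produces a factor that decreases rapidly in $\mu$, uniformly in $y$, $\xi$ and the base point.

Now expand the volume form. Since $\mu_e=m_e$, each component of $y^{-1}dM\,\mu$ is a combination of the following terms, with smooth coefficients of size $O(|\mu|)$:

* $y^{-1}$ times a smooth one-form;
* $\ell_e/y$ times a smooth one-form, where $m_e\neq0$;
* $y^{-1}d\log t_e$ or $y^{-1}d\log\bar t_e$, where $m_e\ne0$.

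When $m_e\ne0$, the Gaussian supplies a factor $e^{-c\ell_e/y}$. Suppose a term of the expansion contains $k$ factors $\ell_e/y$ and $l\le2$ logarithmic differentials of $t_e,\bar t_e$. Its integral over $t_e$ is bounded by a constant times
$$\int(\ell_e/y)^k\,(y|t_e|)^{-l}\,e^{-c\ell_e/y}\,d^2t_e.$$
This is $O(1)$ if $k=l=0$, and $O(1/y)$ otherwise. For $l\le1$ this follows from the integrability of $\ell_e^k|t_e|^{-l}$. For $l=2$ the integral is at most a constant times
$$y^{-2}\int_0^\infty(\ell/y)^ke^{-c\ell/y}\,d\ell=O(1/y).$$

Thus every term containing a factor $dM\,\mu$ contributes $O(1/y)$, also after summation over $m$. By dominated convergence, (6.1) tends, uniformly in $\xi$, to
$$\sum_me^{2\pi i\mu\cdot u}\,\mathrm{vol}(du)=\sum_{b\in L^g}e^{2\pi i\xi(a,b)}\,\delta(u'+b)\,\mathrm{vol}(du).$$
The current $\delta(u'+b)\,\mathrm{vol}(du)$ is the torus average of the graph $w=\Omega_0a-b$. Integration over $\xi$ retains the graphs of degree $\beta$. By the proof of Proposition 3, these graphs, for $a\in\mathcal S$, make up $\sigma_*\mathcal L_\beta$ on the support of the test form. ∎

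## 7. Proof of Theorem D

By Proposition 7, the classes $Z_\beta(\kappa/s)$ solve $\partial_s\Phi=\frac1{8\pi}\mathfrak r_\kappa(\Phi)$ for $s>0$. By Proposition 8, they tend to the Gromov–Witten classes as $s\to0$.

Induct on $3g-3+n$. For each $\beta$ the equation is then a linear differential equation with known polynomial inhomogeneous term. Uniqueness of solutions gives, coefficientwise,
$$Z_\bullet(\kappa/s)=R_\kappa^{s/(8\pi)}\,\mathcal C .$$

In particular, $\mathcal C=R_\kappa^{-1/(8\pi)}Z_\bullet(\kappa)$. For each $(g,n)$, the right side is a polynomial expression in finitely many series that converge absolutely at $T=\xi+i\kappa$. So $\mathcal C_{g,n}(T)$ converges absolutely throughout $\mathfrak T$. Convexity of the exponential makes the convergence locally uniform.

Setting $s=1$ now gives
$$\widehat{\mathcal C}_{g,n}(T)=[\nu^*\Theta(T)],$$
and Proposition 5 gives (2.2). ∎
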